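\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\keywords{SRB measure, infinite dimensional dynamical systems, coupled map lattices, nonuniform expansion, space-time chaos}

\title[SRB Measures without Partial Hyperbolicity]{SRB Measures without Partial Hyperbolicity for a Class of Strongly Coupled Map Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\pagestyle{plain}

\begin{abstract}
We construct SRB measures for a $C^2$ open class of infinite lattices of strongly coupled circle maps which need not be partially hyperbolic and may have attracting fixed points. The measure has full support, is mixing in space and time, and describes the statistics of Lebesgue almost every orbit. No noise is added and no parameters are excluded.
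\end{abstract}
\maketitle

\section{Introduction}

An SRB measure of a finite dimensional dissipative system has two roles. Geometrically, it is smooth along unstable manifolds. Statistically, under suitable hypotheses, it is the state which one observes when the initial point is chosen at random. Beyond uniform and partial hyperbolicity such measures are hard to find, and a basic obstruction is that contracting regions can capture orbits and create sinks. For this reason the theorems of Jakobson \cite{J} and of Benedicks and Young \cite{BeY} hold only after an exclusion of parameters. See \cite{Y1} for a survey.

The infinite dimensional theory called for by Eckmann and Ruelle \cite{ER} has developed along two lines. The first deals with maps of Hilbert and Banach spaces having finitely many unstable directions. SRB measures of such maps are characterized by the entropy formula \cite{BY}, \cite{LMZ}. They have been constructed under partial hyperbolicity by Lian, Liu and Lu \cite{LLL1}, \cite{LLL2}, by parameter exclusion \cite{LWY}, and in the presence of noise \cite{LLLZ}. The second line deals with spatially extended systems, which have infinitely many unstable directions. Here SRB measures are known for weakly coupled lattices of uniformly expanding, uniformly hyperbolic or piecewise expanding maps \cite{BS}, \cite{PS}, \cite{BK}, \cite{KL}, and for certain piecewise expanding lattices with rare strong interactions or with several phases \cite{KL2}, \cite{BaK}, \cite{dM}. These are the results closest to ours. They rely on uniform expansion or hyperbolicity, and so do not cover systems with sinks.

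Numerical work suggests that in an extended system sinks need not be an obstruction: a turbulent state can persist beside a stable laminar one, and the attractors of the finite lattices can become irrelevant as the lattice grows \cite{CK}, \cite{CM}. In this paper we prove a statement of this kind for an open class of smooth systems on $\mb Z^d$. As a function of each of two opposite neighbors, the local rule is assumed to be a circle covering which expands strongly on most of the circle. It may contract strongly on the rest, and its dependence on the remaining variables is arbitrary. We show that the iterates of Lebesgue measure converge to a mixing SRB measure whose basin has full Lebesgue measure. The class contains explicit real analytic, diffusively coupled lattices which have a sink, as do all their finite periodic versions. To our knowledge these are the first open sets of smooth deterministic lattices with a sink for which Lebesgue measure is proved to converge to a mixing SRB measure.

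The usual tools are not available here. There is no invariant splitting along which to push a disc forward as in \cite{LLL2}, and no uncoupled system to perturb. Instead we use that, along an edge of the light cone, the dynamics is an infinite triangular system of circle maps. Such a structure is familiar from permutive cellular automata \cite{H} and dual-unitary circuits \cite{BKP}. A ray along this edge can lose its bounded distortion for a long time, and can then spoil the rays which it drives. However, there are two families of rays, and they cross. We show that damage is confined to the places where both families are damaged, and that these are sparse on every scale. The proof combines a coupling by extraction of uniform components, as in \cite{Y2}, with a hierarchy of sparse errors in the spirit of G\'acs \cite{G}.

The result complements \cite{LLL2} and does not contain it. It does not treat partial differential equations, and it does not allow critical points in the two distinguished variables. Section 2 contains the statements and Section 3 the proofs. Some elementary facts on circle coverings are collected in Appendix A.

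\section{Settings and Main Results}

Let $d\ge1$, $\mb T=\mb R/\mb Z$ and $X=\mb T^{\mb Z^d}$. We write $|\cdot|$ for the maximum norm on $\mb Z^d$ and $\mb Z^{d+1}$, and give $X$ the metric $\sup_j2^{-|j|}\mathrm{dist}(x_j,x'_j)$. Let $\Leb$ be the product Lebesgue measure and let $T_j$, $j\in\mb Z^d$, be the translations of $X$. Put $\mc N=\{0,\pm e_1,\dots,\pm e_d\}$. A $C^2$ map $\Phi:\mb T^{\mc N}\to\mb T$ defines the coupled map lattice
$$F:X\to X,\qquad F(x)_j=\Phi\big((x_{j+v})_{v\in\mc N}\big).$$

An {\bf edge map} is a map $\varphi:\mb T\to\mb T$ obtained from $\Phi$ by fixing all variables except the one with index $e_1$, or all except the one with index $-e_1$. Let $A\ge1$ be an integer and $0<\e\le p<1$. A point $u$ is {\bf regular} for $\varphi$ if
$$|\varphi'|\ge\e^{-1}\quad\text{and}\quad|\varphi''|\le\e|\varphi'|^2\qquad\text{on }[u-\e,u+\e].$$
We require of every edge map $\varphi$ that
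\begin{itemize}
\item[C1)] $|\varphi'|\ge\e^A$ and $|\varphi''|\le\e^{-A}$ on $\mb T$;
\item[C2)] the irregular points of $\varphi$ have Lebesgue measure at most $p$.
\end{itemize}

Let $\mc P$ be the set of product measures on $X$ whose factors have densities $\rho_j$ with $\mathrm{Lip}(\log\rho_j)\le1$. It contains $\Leb$ and uncountably many mutually singular measures.

An invariant measure $\mu$ lifts to a measure $\hat\mu$ on the space of backward orbits $(x(s))_{s\le0}$. Let $\xi$ be the partition of this space according to the values $x_j(s)$ with $j_1+s<0$. Two backward orbits in the same element of $\xi$ are at distance at most $2^{s}$ at time $s$, so the elements of $\xi$ are pieces of unstable sets. At time $0$, the coordinates which $\xi$ does not prescribe are the $x_j(0)$ with $j_1\ge0$.

\begin{definition}\label{D:SRB}
An $F$-invariant Borel probability measure $\mu$ is an {\bf SRB measure} if, for every finite $\Lambda\subset\{j_1\ge0\}$, the conditional law of $(x_j(0))_{j\in\Lambda}$ on $\hat\mu$-almost every element of $\xi$ is equivalent to Lebesgue measure on $\mb T^\Lambda$.
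\end{definition}

If such a measure is translation invariant, then all its finite dimensional marginals are equivalent to Lebesgue measure. In particular it has full support, and it has the absolute continuity property used for lattices in \cite{BK}, \cite{KL}.

\begin{theorem}\label{T:Main}
For all $d$, $A$ and $\gamma\ge2$ there is $p_0>0$ with the following property. If C1) and C2) hold with $\e\le p\le p_0$, then $F$ has a translation invariant SRB measure $\mu$ satisfying (1)--(4) below. Here $\Lambda\subset\mb Z^d$ is any finite set, $\psi,\psi'$ are Borel functions of $(x_j)_{j\in\Lambda}$ bounded by $1$, and $C$ depends only on $d,A,\gamma,\Lambda$.
\begin{itemize}
\item[(1)] For every $\nu\in\mc P$ and $t\ge1$,
$$|\nu(\psi\circ F^t)-\mu(\psi)|\le Ct^{-\gamma}.$$
\item[(2)] For all $t\ge0$ and $j\in\mb Z^d$,
$$|\mu(\psi\cdot\psi'\circ T_jF^t)-\mu(\psi)\mu(\psi')|\le C(1+t+|j|)^{-\gamma}.$$
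\item[(3)] For every $\nu\in\mc P$ and $\nu$-a.e. $x$, the measures $\frac1t\sum_{s<t}\delta_{F^sx}$ converge weakly to $\mu$.
\item[(4)] Volumes of every finite dimension grow exponentially: for $\mu$-a.e. $x$,
$$\liminf_{t\to\infty}\frac1t\log\left|\det\left(\frac{\partial(F^tx)_{i-te_1}}{\partial x_j}\right)_{i,j\in\Lambda}\right|\ge\frac{\#\Lambda}2\log\frac1\e .$$
\end{itemize}
\end{theorem}

\begin{cor}\label{C:Example}
Fix $c\in(0,1)$ and a rational $\sigma\in(0,\frac1{2d}]$. For integers $L$ with $\sigma L\in\mb Z$ and for $\omega\in\mb T$, let
$$F(x)_j=\omega+(1-2d\sigma)f(x_j)+\sigma\sum_{v\in\mc N\setminus\{0\}}f(x_{j+v})\pmod 1,$$
where $f(u)=Lu-\frac{L-c}{2\pi}\sin2\pi u$. For every $\gamma\ge2$ and all sufficiently large $L$, the conclusions of Theorem \ref{T:Main} hold for every $\omega$, and for every local rule $C^2$ close to one of these. For $\omega=0$ and for all nearby rules, $F$ has a constant fixed point which attracts a neighborhood of itself in the uniform metric.
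\end{cor}

\begin{remark}
\begin{itemize}
\item[(i)] In the last case of Corollary \ref{C:Example} the sink lies in the support of $\mu$. Hence there is no uniformly expanded subbundle over the support, and $F$ is not partially hyperbolic there. On every finite periodic lattice the basin of the sink has positive volume. By (3), on $\mb Z^d$ it has Lebesgue measure zero.
\item[(ii)] Property (1) determines $\mu$ uniquely. Some restriction on $\nu$ is necessary, since a product of smooth measures supported near the sink converges to the sink.
\item[(iii)] Conditions C1) and C2) are unchanged if one adds to $\Phi$ any $C^2$ function of the variables other than those with indices $\pm e_1$. In particular, the on-site map may have critical points.
\item[(iv)] The constant in (1) does not depend on $\Phi$. Therefore $\mu$ depends weakly continuously on $\Phi$, also at the parameters where sinks are born.
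\end{itemize}
\end{remark}

\section{Proof of Theorem \ref{T:Main}}

Choose $x$ with law $\nu\in\mc P$ and put $x(j,t)=(F^tx)_j$. We call this the {\it process}, and its independent initial values $u_j=x_j$ the {\it variables}. Points $z=(j,t)\in\mb Z^{d+1}$ are {\it sites}, $t_z$ is the time of $z$, and $B(z,\rho)$ is the closed ball in $\mb Z^{d+1}$. The {\it parents} of $(j,t)$ are the sites $(j+v,t-1)$, $v\in\mc N$. Conditional probabilities given some of the variables are defined by integration over the others, and bounds on them are meant for all values of the given variables.

\subsection{Rays}
The {\it label} of a site is $\lambda(j,t)=j+te_1$. The sites with label $m$ form the {\it ray} $m$, and we put $y_m(t)=x(m-te_1,t)$. The parents of a site with label $m$ have labels $m-e_1+v$, $v\in\mc N$. One of these labels is $m$. The other $2d$, called the {\it inputs} of $m$, are labels $m'$ with $1\le|m'-m|=m_1-m'_1\le2$. Hence
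\begin{equation}\label{E:Ray}
y_m(0)=u_m,\qquad y_m(t+1)=\varphi_{m,t}(y_m(t)),
\end{equation}
where $\varphi_{m,t}$ is an edge map determined by the inputs. By induction,
\begin{equation}\label{E:Cone}
y_m(t)\text{ depends only on the }u_{m'}\text{ with }|m'-m|\le\min\{m_1-m_1',\,2t\}.
\end{equation}
In particular the maps $\varphi_{m,t}$ depend only on variables with $m'_1<m_1$.

Given all variables other than $u_m$, the recursion (\ref{E:Ray}) is of the kind studied in Appendix A. For the site $z$ with label $m$ and time $t\ge0$, let $D(z)$ be the number $D_t$ defined there. It is the Lipschitz constant of the logarithm of the density of $x(z)$, conditioned on the other variables and on the branches which the ray has visited before time $t$.

The reflection $j_1\mapsto-j_1$ preserves C1), C2) and $\mc P$. So every notion and statement below has a {\it mirror} version, with labels $j-te_1$. By translation in time, everything also applies to processes started at a time other than $0$. Their variables are again indexed by labels.

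\subsection{A hierarchy of bad sites}
Set
$$\kappa=2d+10,\quad M=4\kappa,\quad\beta=4\kappa(d+2+\gamma),\quad\delta=\frac1{100M},\quad\theta_n=\frac{2^{-n}}{6A+3}.$$
Starting from a large integer $r_0$, $w_0=1$ and $\delta_0=\delta/2$, define
$$r_{n+1}=r_n^\kappa,\quad w_{n+1}=r_n^{\kappa-2},\quad\delta_{n+1}=\delta_n+r_n^{-1/2},\quad h_n=\delta_nr_n,\quad q_n=r_n^{-\beta}.$$
Note that $r_{n+1}^{d+2+\gamma}=q_n^{-1/4}$. We take $r_0$ so large, depending on $d,A,\gamma$, that
$$\delta_n\le\delta,\qquad\theta_n\ge8/r_n,\qquad4w_n\le h_n,\qquad e^{-w_{n+1}}\le q_{n+1}^2\qquad(n\ge0),$$
and that the finitely many inequalities of the form $Cr_n^a\le r_n^b$, $a<b$, used below hold. The number $p_0$ is chosen after $r_0$.

\begin{definition}
\begin{itemize}
\item[(a)] A site $(j,t)$ is {\bf $0$-bad} if $t\ge1$ and at least one of the two values $x(j\pm e_1,t-1)$ is irregular for the edge map obtained by fixing the other parents at their values. A site $z$ is {\bf $(n+1)$-bad} if $B(z,w_{n+1})$ contains more than $r_n^{d+2}$ $n$-bad sites.
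\item[(b)] The {\bf last $\ell$ sites} of $z$ are $z+i(e_1,-1)$, $0\le i<\ell$. The site $z$ is {\bf $n$-clean} if for every $\ell\ge1$ at most $\theta_n\ell$ of its last $\ell$ sites are $n$-bad. Otherwise it is {\bf $n$-dirty}.
\item[(c)] An {\bf $n$-predecessor} of $z$ is a site $z'$ with $|\lambda(z')-\lambda(z)|\le h_n$ and $r_n\le t_z-t_{z'}\le2r_n$. An {\bf $n$-failure} is an $n$-dirty site all of whose $n$-predecessors are $n$-clean.
\end{itemize}
\end{definition}

Being $n$-bad is the same notion in the mirror version. It is determined by the process on $B(z,2w_n)$, and no site with $t\le-2w_n$ is $n$-bad. An $n$-bad site is $n$-dirty. A ray which is $n$-clean at some time stays so until it meets an $n$-bad site.

A {\it path} is a sequence of distinct sites in which consecutive sites are at distance at most $2$. Suppose that $\#(Z\cap B(z,\rho))\le K$ for every $z\in Z$. Cutting a path of $\ell$ sites into pieces of $\lceil\rho/2\rceil$ sites, we see that it contains at most
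\begin{equation}\label{E:Count}
K(1+2\ell/\rho)
\end{equation}
points of $Z$. This applies to the set of $n$-bad sites which are not $(n+1)$-bad, with $K=r_n^{d+2}$ and $\rho=w_{n+1}$.

\begin{lemma}\label{L:Sparse}
\begin{itemize}
\item[(1)] If $z$ is $n$-dirty, then some site of $B(z,w_{n+1}/2)$ with time at most $t_z$ is an $n$-failure or is $(n+1)$-dirty.
\item[(2)] For $n\ge1$, a path of $\ell$ $n$-clean sites contains at most $(w_n+\ell)/r_0$ $0$-dirty sites.
\item[(3)] If $z$ is $n$-clean, then at most $\theta_0\ell+w_n$ of its last $\ell$ sites are $0$-bad.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z_n$ be the set of sites which are $n$-dirty and $(n+1)$-clean. If $z\in Z_n$, then by (\ref{E:Count}) there is $\ell$ with
$$\theta_n\ell<\#\{n\text{-bad sites among the last }\ell\}\le\tfrac12\theta_n\ell+r_n^{d+2}(1+2\ell/w_{n+1}).$$
Since $\theta_n\ge8/r_n$, this forces $\ell\le r_n^{d+3}$. Thus every point of $Z_n$ has an $n$-bad site among its last $r_n^{d+3}$ sites. Points of $Z_n$ are not $(n+1)$-bad, so
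\begin{equation}\label{E:Zn}
\#\big(Z_n\cap B(z,w_{n+1}/2)\big)\le r_n^{2d+5}\qquad(z\in Z_n).
\end{equation}

If (1) were false, we could pass from $z$ to an $n$-dirty $n$-predecessor $r_n^{2d+5}$ times in succession. Indeed each step has length at most $3r_n$, and $3r_n^{2d+6}\le w_{n+1}/2$. All these sites would lie in $Z_n$, contrary to (\ref{E:Zn}).

A $0$-dirty and $n$-clean site lies in $Z_i$ for some $i<n$. By (\ref{E:Count}) and (\ref{E:Zn}), the number in (2) is at most $\sum_{i<n}r_i^{-3}(w_{i+1}+4\ell)\le(w_n+\ell)/r_0$.

Part (3) is trivial for $n=0$. For $n\ge1$, a $0$-bad site is either $n$-bad, or $i$-bad and not $(i+1)$-bad for some $i<n$. So (\ref{E:Count}) bounds the number in (3) by $\theta_n\ell+(w_n+\ell)/r_0\le\theta_0\ell+w_n$.
\end{proof}

\subsection{Coupling}
For $n\ge1$ and a site $z$, put
\begin{align*}
Q_n(z)&=\{m:|m-\lambda(z)|\le20w_n\},\\
\Sigma_n(z)&=\{z':\lambda(z')\in Q_n(z),\ 2w_n\le t_z-t_{z'}\le3w_n\}.
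\end{align*}

\begin{lemma}\label{L:Coupling}
Consider two processes with initial laws in $\mc P$, both started before time $t_z-3w_n$. In each of them fix arbitrary values of the variables with labels outside $Q_n(z)$. If $p_0$ is small, the remaining variables can be coupled so that the following holds with probability at least $1-e^{-w_n}$: if all sites of $\Sigma_n(z)$ are $n$-clean for both processes, then the processes coincide on $B(z,2w_n)$.
\end{lemma}

\begin{proof}
Write $w=w_n$, $Q=Q_n(z)$ and $t_0=t_z-3w$. Attach to each site an independent coin, which shows tails with probability $8\e$. We treat the labels $m\in Q$ in order of increasing $m_1$, sampling $u_m$ in both processes and defining a time $\tau_m\in[t_0,t_0+w]$. When $m$ is treated, the maps $\varphi_{m,t}$ of both processes are already known.

Let $s_m$ be the maximum of $t_0$ and of the times $\tau_{m'}$ of the inputs $m'\in Q$ of $m$. Sample the branches of the two rays independently up to time $s_m$. Then, for $t=s_m,s_m+1,\dots$, proceed as follows.
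\begin{itemize}
\item If $t=t_0+w$, sample the two values $y_m(t)$ independently from their current conditional densities, put $\tau_m=t$, and stop.
\item Otherwise, if both current densities have $D_t\le2\e$, split them as in Lemma \ref{L:Split} and look at the coin of the site. On heads, give both $y_m(t)$ the same uniformly distributed value, put $\tau_m=t$, and stop. On tails, replace each density by its residual.
\item If we have not stopped, sample the next branches independently and go on to $t+1$.
\end{itemize}
The branches and the final value determine $u_m$. Each step disintegrates the current conditional law of $u_m$. Hence, in each process, $u_m$ has its prescribed law given everything sampled for earlier labels, and we have defined a coupling.

Suppose that $\tau_m<t_0+w$ for all $m\in Q$. We have $\tau_m\ge\tau_{m'}$ for the inputs $m'\in Q$ of $m$. By induction on $t$, the two values $y_m(t)$ therefore agree whenever $t\ge\tau_m$ and the site, together with its ancestors down to time $t_0$, has its label in $Q$. This covers $B(z,2w)$, whose times lie in $[t_0+w,t_0+5w]$ and whose ancestors have labels within $4w+10w$ of $\lambda(z)$.

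Suppose instead that $\tau_m=t_0+w$ for some $m$. Follow the ray $m$ backward from time $\tau_m$ to time $s_m$. If $s_m>t_0$, jump at that time to an input $m'$ with $\tau_{m'}=s_m$, and continue in the same way. Each jump lowers $m_1$. We obtain a path in $\Sigma_n(z)$ with $w$ steps along rays and at most $40w$ jumps.

Each step along a ray ends at a site where the procedure did not stop. By Lemma \ref{L:Distortion}, that site is $0$-dirty for one of the processes, or its coin shows tails. If $\Sigma_n(z)$ is $n$-clean for both processes, Lemma \ref{L:Sparse}(2) shows that the first case occurs at most $86w/r_0\le w/2$ times. So at least $w/2$ of these coins show tails. The probability that such a path exists is at most
$$(41w)^d(2d+2)^{42w}\,2^w(8\e)^{w/2},$$
which is at most $e^{-w}$ if $p_0$ is small.
\end{proof}

\subsection{Failures are rare}
The following is the main estimate. It holds whatever the rays outside a thin tube may do.

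\begin{prop}\label{P:Failure}
If $p_0$ is small, then for every $n\ge0$, every $\nu\in\mc P$ and every site $z$,
$$\mb P\big(z\text{ is an $n$-failure}\ \big|\ u_m,\ |m-\lambda(z)|>h_n\big)\le q_n .$$
\end{prop}

We argue by induction on $n$, for the statement and its mirror version together.

\begin{proof}[Proof for $n=0$]
Let $Q=\{m:|m-\lambda(z)|\le h_0\}$ and $t_+=\max\{t_z-r_0,0\}$. Suppose $z$ is a $0$-failure. Then $D\le1$ at time $t_+$ on all rays of $Q$, by Lemma \ref{L:Distortion}, and the ray of $z$ has a $0$-bad site with time in $(t_+,t_z]$.

A density with $D\le1$ is bounded by $e$. So for $m\in Q$ and any $t\ge0$, the probability that $D\le1$ on the ray $m$ at time $t$ and $y_m(t)$ is irregular for $\varphi_{m,t}$ is at most $ep$. Discard these events for $m\in Q$ and $t_+\le t<t_z$. By (\ref{E:Step}), $D\le1$ then holds on all rays of $Q$ throughout $[t_+,t_z]$.

Consequently all parents of the $0$-bad site have $D\le1$, and their values lie in the subset of $\mb T^{\mc N}$ where the variable with index $-e_1$ is irregular. This subset has measure at most $p$. On the event that all parents have $D\le1$, their joint law has density at most $e^{2d+1}$. To see this, integrate their variables one at a time in order of decreasing $m_1$, using (\ref{E:Cone}).

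The total probability is at most $r_0(2h_0+1)^dep+r_0e^{2d+1}p$, which is at most $q_0$ for small $p_0$.
\end{proof}

For the rest of this subsection we assume the proposition for $n$, and write
$$r=r_n,\quad h=h_n,\quad W=w_{n+1},\quad S=rW,\quad R=r_{n+1}=rS,\quad q=q_{n+1}.$$

\begin{lemma}\label{L:Few}
Let $\Omega$ be a set of at most $R^{d+2}$ sites. With probability at least $1-q^2$, the labels of the $n$-failures in $\Omega$ are covered by $M$ balls of radius $r$. This remains true conditionally on any variables at distance more than $h$ from $\lambda(\Omega)$.
\end{lemma}

\begin{proof}
If there is no such cover, there are $M+1$ failures whose labels are pairwise more than $r$ apart. Fix $M+1$ sites with such labels and order them by the first coordinate of the label. Let $m$ precede $\tilde m$.

The failure event at $m$ depends on the rays within $h+4w_n\le2h$ of $m$. Suppose that one of these rays depends on a variable $u_{m'}$ with $|m'-\tilde m|\le h$. Then $m'_1\ge m_1-h$, so (\ref{E:Cone}) gives $|m'-m|\le5h$. Hence $|\tilde m-m|\le6h\le r$, which is false.

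We can therefore integrate over the $h$-neighborhoods of the labels one after another, starting with the last. All $M+1$ sites fail with probability at most $q_n^{M+1}$. Finally, $(R^{d+2}q_n)^{M+1}\le q_n^{M/2}=q^2$.
\end{proof}

The next lemma is the place where the two families of rays are played against each other.

\begin{lemma}\label{L:Confine}
Let $j_0\in\mb Z^d$ and $T\le30W$. With probability at least $1-2q^2$, the cone $\Delta=\{(j,t):|j-j_0|\le2(T-t)\}$ contains at most $r^{d+2}$ $n$-bad sites.
\end{lemma}

\begin{proof}
All $n$-bad sites of $\Delta$ lie in $\Omega=\Delta\cap\{t>-2w_n\}$, which has at most $R^{d+2}$ points. Assume that the conclusions of Lemma \ref{L:Few} and of its mirror version hold for $\Omega$. Let $K^\pm$ be the largest number of $n$-bad sites of $\Delta$ whose values of $j_1\pm t$ are pairwise at least $r$ apart.

Let $z\in\Delta$ be $n$-bad. If it is not an $n$-failure, it has an $n$-dirty $n$-predecessor. Going back along the ray of that predecessor, we find an $n$-bad site $z'$ with
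$$|\lambda(z')-\lambda(z)|\le h,\qquad s:=t_z-t_{z'}\ge r.$$
The position $j$ has moved by at most $s+h\le2s$, so $z'\in\Delta$. The quantity $j_1-t=\lambda_1-2t$ has increased by at least $2r-h\ge r$. Repeating this, we must reach an $n$-failure in fewer than $K^-$ steps. Hence the labels of all $n$-bad sites of $\Delta$ lie in $M$ balls of radius $r+hK^-$. It follows that
$$K^+\le M(3+2\delta K^-),\qquad\text{and symmetrically}\qquad K^-\le M(3+2\delta K^+).$$
Since $2M\delta=1/50$, we get $K^\pm\le4M$ and $hK^\pm\le r$.

Thus on the $n$-bad sites of $\Delta$ the label takes at most $M(4r+1)^d$ values, and $j_1-t$ takes at most $M(4r+1)$ values. These two data determine the site, and $M^2(4r+1)^{d+1}\le r^{d+2}$.
\end{proof}

We now give two ways of tracing an $(n+1)$-bad site back to an earlier $(n+1)$-dirty one. The first applies everywhere but lets the label move fast. The second applies away from $n$-failures and lets the label move only slowly.

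\begin{lemma}\label{L:Fast}
Conditionally on the variables outside $Q_{n+1}(z)$, the probability that $z$ is $(n+1)$-bad while all sites of $\Sigma_{n+1}(z)$ are $(n+1)$-clean is at most $3q^2$.
\end{lemma}

\begin{proof}
Write $z=(j_0,t_z)$ and let $\Delta$ be the cone of Lemma \ref{L:Confine} with $T=t_z+20W$. It contains $B(z',W)$ whenever $\lambda(z')\in Q_{n+1}(z)$ and $t_{z'}\le t_z$.

If $t_z\le3W$, then by (\ref{E:Cone}) the process on $B(z,2W)$ depends only on variables in $Q_{n+1}(z)$. The conditioning is then irrelevant, and $z$ is $(n+1)$-bad with probability at most $2q^2$ by Lemma \ref{L:Confine}.

If $t_z>3W$, start a second process from $\Leb$ at time $t_z-3W-1$. Sample its variables outside $Q_{n+1}(z)$, and couple the rest to the first process by Lemma \ref{L:Coupling}. The apex of $\Delta$ comes $23W+1$ steps after the start of the second process, so Lemma \ref{L:Confine} applies to that process. Thus, with probability at least $1-2q^2$, for the second process $z$ is not $(n+1)$-bad and $\Sigma_{n+1}(z)$ is $(n+1)$-clean. In that case the event in the statement implies that the processes differ on $B(z,2W)$ although $\Sigma_{n+1}(z)$ is clean for both. This has probability at most $e^{-W}\le q^2$.
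\end{proof}

\begin{lemma}\label{L:Slow}
Let $z$ be $(n+1)$-bad. Suppose there is no $n$-failure with label within $S$ of $\lambda(z)$ and time in $[t_z-2S,t_z+W]$. Then there is an $(n+1)$-dirty site with label within $\delta_nS+4W$ of $\lambda(z)$ and time in $[t_z-2S,t_z-S]$.
\end{lemma}

\begin{proof}
Take an $n$-bad site in $B(z,W)$. Its label is within $2W$ of $\lambda(z)$. Pass repeatedly to $n$-dirty $n$-predecessors until the time is first at most $t_z-S$. The total loss of time is at most $S+W+2r\le S+2W$, so the label moves by at most $\delta_n(S+2W)\le\delta_nS+W$. Apply Lemma \ref{L:Sparse}(1) at the site reached. This changes the label by at most $W$ and lowers the time by at most $W/2$. All sites involved lie in the region which is free of $n$-failures. So every step is possible, and the final site is $(n+1)$-dirty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Failure} for $n+1$]
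Let $z_*$ have label $m_*$ and time $t_*$. Put $H=h_{n+1}=\delta_nR+r^{1/2}S$, and fix the variables $u_m$ with $|m-m_*|>H$. Let
$$\Omega=\{z:|\lambda(z)-m_*|\le H-S,\ t_*-2R\le t_z\le t_*+W\}.$$
This set has at most $R^{d+2}$ points. By Lemmas \ref{L:Few} and \ref{L:Fast}, outside an event of probability at most $4R^{d+2}q^2\le q$, we have:
\begin{itemize}
\item[(a)] the labels of the $n$-failures in $\Omega$ are within $r$ of $M$ points $m^1,\dots,m^M$;
\item[(b)] for every $(n+1)$-bad $z\in\Omega$, the set $\Sigma_{n+1}(z)$ contains an $(n+1)$-dirty site.
\end{itemize}
We show that $z_*$ is not an $(n+1)$-failure when (a) and (b) hold. Suppose it is one. We construct a sequence of $(n+1)$-dirty sites with decreasing times, starting from $z_*$.

Assume that the current site has time greater than $t_*-R$ and label within $H-2S$ of $m_*$. The site of its ray at time $t_*-R$ is an $(n+1)$-predecessor of $z_*$, so it is $(n+1)$-clean. Hence the ray has an $(n+1)$-bad site $z$ after time $t_*-R$ and not later than the current site. If $\lambda(z)$ is within $r+S$ of some $m^i$, choose the next site by (b), and call the step {\it fast}. Otherwise choose it by Lemma \ref{L:Slow}, and call the step {\it slow}.

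We check that the new label is again within $H-2S$ of $m_*$. Each slow step lowers the time by at least $S$, so there have been at most $R/S=r$ of them. Together they move the label by at most $r(\delta_nS+4W)=\delta_nR+4S$. A fast step begins and ends within $r+S+20W\le2S$ of a single $m^i$. Let $I\subset\mb R$ be the union of the $M$ intervals of length $4S$ centered at the numbers $|m^i-m_*|$, and let $g(m)$ be the measure of $[0,|m-m_*|]\setminus I$. Then $g$ is $1$-Lipschitz, is unchanged by fast steps, and satisfies $g(m)\ge|m-m_*|-4MS$. So the new label $m$ satisfies
$$|m-m_*|\le\delta_nR+(4M+4)S\le H-2S.$$

The construction therefore continues until it yields an $(n+1)$-dirty site with time in $[t_*-R-2S,t_*-R]$ and label within $H$ of $m_*$. This site is an $(n+1)$-predecessor of $z_*$, a contradiction.
\end{proof}

\subsection{Loss of memory}
We next derive bounds which are uniform in time.

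\begin{lemma}\label{L:Dirty}
For all $n$, $\nu\in\mc P$ and $z$, we have $\mb P(z\text{ is $n$-dirty})\le q_n^{1/2}$.
\end{lemma}

\begin{proof}
Fix $T$, and let $\pi_n$ be the supremum of this probability over the sites with $t_z\le T$. For large $n$ we have $T-r_n\le-2w_n$. Then all $n$-predecessors of such sites are $n$-clean, and $\pi_n\le q_n$ by Proposition \ref{P:Failure}. For every $n$, Lemma \ref{L:Sparse}(1) gives $\pi_n\le r_{n+1}^{d+1}(q_n+\pi_{n+1})$. If $\pi_{n+1}\le q_{n+1}^{1/2}$, the right side is at most $2r_{n+1}^{d+1}q_n\le q_n^{1/2}$. The lemma follows by downward induction.
\end{proof}

\begin{lemma}\label{L:Forget}
Let $n\ge1$, and let $\psi$ be a Borel function of $(x_i)_{|i|\le w_n}$ with $|\psi|\le1$. There is a number $c_n(\psi)$ such that, for every $\nu\in\mc P$ and every site $z=(j,t)$ with $t>3w_n$,
$$\mb E\,\Big|\mb E\big(\psi(T_jF^tx)\ \big|\ u_m,\ m\notin Q_n(z)\big)-c_n(\psi)\Big|\le r_{n+1}^{-\gamma}.$$
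\end{lemma}

\begin{proof}
Let $c_n(\psi)=\Leb(\psi\circ F^{3w_n+1})$. Couple the process, as in the proof of Lemma \ref{L:Fast}, to one started from $\Leb$ at time $t-3w_n-1$. By Lemmas \ref{L:Coupling} and \ref{L:Dirty}, the left side is at most
$$2\big(2(41w_n)^{d+1}q_n^{1/2}+e^{-w_n}\big)\le q_n^{1/4}\le r_{n+1}^{-\gamma}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{T:Main}}
Below, $n\ge1$ is always so large that $\Lambda\subset\{|i|\le w_n\}$. The bounded range of times and distances which this leaves out is absorbed in the constant $C$.

\medskip
{\it Existence of $\mu$, and (1).} By Lemma \ref{L:Forget}, $|\nu(\psi\circ F^t)-c_n(\psi)|\le r_{n+1}^{-\gamma}$ for all $t>3w_n$ and $\nu\in\mc P$. So each finite dimensional marginal of $F^t_*\nu$ converges in total variation, and the limit does not depend on $\nu$. These limits define a probability measure $\mu$. It is $F$-invariant because $F$ is continuous, and translation invariant because $F^t_*\Leb$ is. For $3w_n<t\le3w_{n+1}$ we obtain
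$$|\nu(\psi\circ F^t)-\mu(\psi)|\le2r_{n+1}^{-\gamma}\le2t^{-\gamma}.$$

\medskip
{\it Proof of (2) and (3).} We claim that for all $\nu\in\mc P$ and all sites $z=(i,s)$, $z'=(j,t)$ with $s,t\ge0$,
\begin{equation}\label{E:Cov}
\big|\mathrm{Cov}_\nu(\psi\circ T_iF^s,\ \psi'\circ T_jF^t)\big|\le C(1+|z-z'|)^{-\gamma}.
\end{equation}
Choose $n$ with $50w_n\le|z-z'|<50w_{n+1}$. Passing to the mirror version if necessary, we may assume that $|\lambda(z)-\lambda(z')|\ge|z-z'|$. Exchanging the two functions if necessary, we may assume that $\lambda(z)_1\le\lambda(z')_1$.

The first function involves rays within $w_n$ of $\lambda(z)$. If it depended on a variable in $Q_n(z')$, then (\ref{E:Cone}) would give $|\lambda(z)-\lambda(z')|\le42w_n$. So it depends only on the variables outside $Q_n(z')$. If $t\le3w_n$, the second function depends only on variables in $Q_n(z')$, and the covariance vanishes. Otherwise Lemma \ref{L:Forget} bounds it by $2r_{n+1}^{-\gamma}\le2|z-z'|^{-\gamma}$. This proves (\ref{E:Cov}).

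Letting $s\to\infty$ with $t-s$ fixed and using (1), we obtain (2). Since $\gamma\ge2$, (\ref{E:Cov}) also shows that $\frac1t\sum_{s<t}\psi\circ F^s$ has variance $O(1/t)$ under $\nu$. Its mean tends to $\mu(\psi)$ by (1). By the Borel--Cantelli lemma it converges to $\mu(\psi)$ almost surely along the squares, and hence along all $t$ because $\psi$ is bounded. Applying this to a countable family of continuous functions of finitely many coordinates which is dense in $C(X)$, we obtain (3).

\medskip
{\it The SRB property.} Fix $j$ and $n$, and put $K=(2\e)^{-(6A+3)w_n}$ and $\eta=q_n^{1/2}$. Let $z=(j,t)$ with $t\ge1$, and let $m=\lambda(z)$. By Lemmas \ref{L:Sparse}(3) and \ref{L:Distortion}, $D(z)\le K$ when $z$ is $n$-clean. Hence $\mb P(D(z)>K)\le\eta$.

Let $Z$ be the collection of values, up to time $t$, on the rays $m'\ne m$ with $m'_1\le m_1$. By (\ref{E:Cone}), $Z$ does not depend on $u_m$. Given the other variables and a sequence of branches with $D(z)\le K$, the density of $x(z)$ lies between $e^{-K}$ and $e^K$. For a continuous function $\chi$ with values in $[0,1]$, put $\bar\chi(Z)=\int_{\mb T}\chi(Z,y)\,dy$. Then
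\begin{equation}\label{E:AC}
e^{-K}\big(\mb E\bar\chi(Z)-\eta\big)\le\mb E\chi(Z,x(z))\le e^K\,\mb E\bar\chi(Z)+\eta .
\end{equation}

Shift time by $-t$, extend the process by zero before its start, and let $t\to\infty$. By (1) and the continuity of $F$, the law of the process up to time $0$ converges weakly to $\hat\mu$. So (\ref{E:AC}) holds under $\hat\mu$ with $z=(j,0)$. By approximation in $L^1$, it then holds for all Borel $\chi$ with values in $[0,1]$.

Since $\eta\to0$ as $n\to\infty$, the law of $(Z,x_j(0))$ has the same null sets as the product of the law of $Z$ with Lebesgue measure. In other words, the conditional law of $x_j(0)$ given $Z$ is almost surely equivalent to Lebesgue measure. The same then holds given any function of $Z$.

If $j_1\ge0$, then $Z$ determines the element of $\xi$ and all $x_i(0)$ with $i\ne j$ and $i_1\le j_1$. Order a finite set $\Lambda\subset\{j_1\ge0\}$ by increasing first coordinate and condition successively. This gives the property in Definition \ref{D:SRB}.

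\medskip
{\it Proof of (4).} By (\ref{E:Cone}), the matrix in (4) is triangular when $\Lambda$ is ordered by first coordinate. Its diagonal entries are $\prod_{s<t}\varphi'_{m,s}(y_m(s))$, $m\in\Lambda$.

Let $t$ be large and choose $n$ with $r_n\le t<r_{n+1}$, so that $w_n\le\theta_0t$. By Lemmas \ref{L:Sparse}(3) and \ref{L:Dirty}, any given $t$ consecutive sites of a ray include more than $2\theta_0t$ $0$-bad ones with probability at most $q_n^{1/2}\le t^{-2}$. By (1), the same bound holds for the times $1,\dots,t$ when $x$ has law $\mu$.

So for $\mu$-a.e. $x$ and all large $t$, each ray $m\in\Lambda$ has $b\le2\theta_0t$ such sites. By C1) the corresponding product has modulus at least $\e^{-(t-b)+Ab}$. This is at least $\e^{-t/2}$, because $2(A+1)\theta_0\le4/9$. The theorem is proved. \qed

\subsection{Proof of Corollary \ref{C:Example}}
The edge maps are $\sigma f+\mathrm{const}$, and
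$$f'(u)=c+(L-c)(1-\cos2\pi u)\ge c+8(L-c)u^2\qquad(|u|\le1/2).$$
Let $L$ be large, and let $\varphi$ differ from such a map by at most $\sigma c/2$ in the $C^2$ norm. Then $\varphi'\ge\sigma c/2$ and $|\varphi''|\le7\sigma L$ everywhere. For $L^{-1/8}\le|u|\le1/2$ we have $\varphi'\ge4\sigma L^{3/4}$, and so $|\varphi''|\le\sigma^{-1}L^{-1/2}|\varphi'|^2$. Thus C1) and C2) hold with
$$A=5,\qquad\e=L^{-1/4},\qquad p=4L^{-1/8},$$
and Theorem \ref{T:Main} applies for large $L$.

For $\omega=0$ the configuration $0$ is fixed, and the derivative of $F$ there has norm $c<1$ on $\ell^\infty(\mb Z^d)$. So $F$ maps a small uniform ball about $0$ strictly into itself as a contraction. This persists for nearby rules. The fixed point is unique in the ball, so it is translation invariant, that is, constant. \qed

\appendix

\section{Densities under Compositions of Circle Coverings}

Let $\varphi_0,\varphi_1,\dots$ be circle maps satisfying C1), with $\e\le1/10$. Let $y(0)$ have a density $\rho_0$ with $\mathrm{Lip}(\log\rho_0)\le1$, and let $y(t+1)=\varphi_t(y(t))$.

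Put $c_0=0$ and $c_{t+1}=\varphi_t(c_t)$. The {\it branches} at time $t$ are the components of $\mb T\setminus\varphi_t^{-1}(c_{t+1})$. Each of them lies in $\mb T\setminus\{c_t\}$ and is mapped diffeomorphically onto $\mb T\setminus\{c_{t+1}\}$. Given the branches visited before time $t$, the point $y(t)$ has a positive density $\rho_t$. Let $D_t$ be the Lipschitz constant of $\log\rho_t$ on the interval $\mb T\setminus\{c_t\}$, so that $e^{-D_t}\le\rho_t\le e^{D_t}$.

If $J$ is the branch containing $y(t)$, a change of variables gives
$$D_{t+1}\le D_t\sup_J\frac1{|\varphi_t'|}+\sup_J\frac{|\varphi_t''|}{|\varphi_t'|^2}.$$
If $y(t)$ is regular, each half of $[y(t)-\e,y(t)+\e]$ is mapped onto the whole circle, so this interval contains $J$. Therefore
\begin{equation}\label{E:Step}
D_{t+1}\le\begin{cases}\e(D_t+1)&\text{if $y(t)$ is regular for $\varphi_t$},\\ \e^{-3A}(D_t+1)&\text{in all cases.}\end{cases}
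\end{equation}

For $t\ge1$ let $b_t\in\{0,1\}$, with $b_t=1$ whenever $y(t-1)$ is irregular for $\varphi_{t-1}$. Set
$$k_t=\max_{0\le\ell\le t}\Big((6A+3)\sum_{t-\ell<s\le t}b_s-\ell\Big).$$
In Section 3, $b_t$ is the indicator that the site of the ray at time $t$ is $0$-bad, and then $k_t=0$ exactly when that site is $0$-clean.

\begin{lemma}\label{L:Distortion}
For $t\ge1$ we have $D_t\le(2\e)^{1-k_t}$. This remains true if, at any times before $t$, the current density is replaced by one whose logarithm is $1$-Lipschitz on the same interval.
\end{lemma}

\begin{proof}
We have $k_0=0$. Moreover $k_{t+1}=(k_t-1)^+$ if $b_{t+1}=0$, and $k_{t+1}=k_t+6A+2$ if $b_{t+1}=1$. By induction, the density used in the step from $t$ to $t+1$, whether replaced or not, has constant at most $E=(2\e)^{-(k_t-1)^+}$, and $E\ge1$.

If $b_{t+1}=0$, then (\ref{E:Step}) gives $D_{t+1}\le2\e E=(2\e)^{1-k_{t+1}}$. If $b_{t+1}=1$, it gives
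$$D_{t+1}\le2\e^{-3A}E\le(2\e)^{-(6A+1)-k_t}=(2\e)^{1-k_{t+1}},$$
because $(2\e)^{-1}\ge\max\{2,\e^{-1/2}\}$.
\end{proof}

\begin{lemma}\label{L:Split}
Let $\rho$ be a probability density on an interval of length $1$ with $\mathrm{Lip}(\log\rho)\le2\e$. Then $\rho=(1-8\e)+8\e\tilde\rho$, where the {\bf residual} $\tilde\rho$ is a probability density with $\mathrm{Lip}(\log\tilde\rho)\le1$.
\end{lemma}

\begin{proof}
We have $1-2\e\le\rho\le2$, and so $\mathrm{Lip}(\rho)\le4\e$. Hence $\tilde\rho\ge3/4$ and $\mathrm{Lip}(\tilde\rho)\le1/2$.
\end{proof}

\end{document}
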